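\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\TT{{\mathbb T}}
\newcommand\PP{{\mathbb P}}
\newcommand\EE{{\mathbb E}}
\newcommand\BB{{\mathbb B}}
\newcommand\eps{\varepsilon}

\title[Sub-ballistic self-avoiding walks]{Sub-ballistic self-avoiding walks on a Cayley graph where random walk has positive speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duminil-Copin and Hammond asked whether the uniform self-avoiding walk (SAW) on a Cayley graph is ballistic whenever simple random walk is, and Benjamini conjectured that it is. We show that the answer is no. We construct a Cayley graph on which simple random walk has positive speed, while for every $v>0$ an $n$-step SAW reaches distance $vn$ only with exponentially small probability.

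On our graph the two walks differ slightly in the ratio of two diffusion constants. The group measures this ratio at infinitely many scales. The outcome decides whether certain linear operators commute or anticommute, and hence whether the group forgets or retains the past of the walk.
\end{abstract}

\section{Introduction}

Let $G$ be the Cayley graph of an infinite group with respect to a finite symmetric generating set. A \textbf{self-avoiding walk} (SAW) is a path whose vertices are distinct. Let $c_n$ count the $n$-step SAWs from the identity, and let $\PP_n$ be the uniform measure on them. Since $c_{m+n}\le c_mc_n$, the \textbf{connective constant} $\mu=\lim c_n^{1/n}$ exists and $c_n\ge\mu^n$. Write $|g|$ for the distance of $g$ from the identity. The SAW $\pi$ is \textbf{ballistic} if $\liminf_n\EE_n|\pi(n)|/n>0$. It is \textbf{sub-ballistic} if for every $v>0$ there is $\beta>0$ such that
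\begin{equation}\label{sub}
\PP_n\Big(\max_{i\le n}|\pi(i)|\ge vn\Big)\le e^{-\beta n}\qquad\text{for all large }n.
\end{equation}

Ballisticity is known for tessellations of the hyperbolic plane \cite{MW,Pa}, for non-amenable graphs with small spectral radius \cite{NP}, and for nonunimodular transitive graphs \cite{Hu}. Li \cite{Li} proved it for a class of graphs with more than one end, and Lehner, Lindorfer and Panagiotis \cite{LLP} for all transitive graphs with infinitely many ends. In the other direction, Duminil-Copin and Hammond \cite{DH} proved that SAW on $\ZZ^d$, $d\ge2$, is sub-ballistic.

Forbidding a walk to return to its past is expected to push it outwards. Accordingly, \cite[Question 5]{DH} asks whether SAW on a Cayley graph is ballistic whenever simple random walk is, and Benjamini \cite[Section 3]{Be} conjectured that this holds. Our goal is to disprove this conjecture.

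We compare the two walks through random words. The \textbf{letters} are $1$, $t^{\pm1}$, $t^{\pm2}$, $f^{\pm1}$, $u^{\pm1}$. For a word $\xi$, let $|\xi|$ be its number of letters, and let $x(\xi)$ and $y(\xi)$ be the total exponents of $t$ and $f$. The two \textbf{flips} are the substitutions $t\mapsto t^{-1}$ and $f\mapsto f^{-1}$. Random words $\xi_1,\dots,\xi_n$, possibly empty, form a \textbf{$K$-regular sequence} if they satisfy the following.

\begin{assumption}\label{reg}
\begin{enumerate}
\item The joint law is unchanged when a flip is applied to any single $\xi_i$.
\item $\EE|\xi_i|^4\le K$ for all $i$.
\item For each $\varphi\in\{x^2,\ y^2,\ \mathbf 1_{x\ne0},\ \mathbf 1_{|y|=1}\}$ there is $\overline\varphi\in[1/K,K]$ such that, for all intervals $I\subseteq[1,n]$,
\[\Big\|\sum_{i\in I}\varphi(\xi_i)-|I|\,\overline\varphi\Big\|_2\le K|I|^{2/3}.\]
\end{enumerate}
\end{assumption}

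The \textbf{ratio} of the sequence is $\rho=\overline{y^2}/\overline{x^2}$. The \textbf{simple sequence} consists of independent letters, equal to each of $t^{\pm1}$ with probability $2/187$, to each of $t^{\pm2},f^{\pm1},u^{\pm1}$ with probability $1/187$, and to $1$ otherwise. It is regular, with ratio $1/6$. We write $\mathsf H$ for Shannon entropy. Our results are the following.

\begin{theorem}\label{main}
There is a Cayley graph $G$ of a one-ended amenable group such that
\begin{enumerate}
\item[A.] simple random walk on $G$ has positive speed;
\item[B.] SAW on $G$ is sub-ballistic. In particular, its mean square displacement is $o(n^2)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{group}
Given $K$ and $\rho_*<1/6$, there are an amenable group $\Gamma_0=\langle t,f,u\rangle$ with $u^3=1$ and sequences $n_k\to\infty$, $\eps_k\to0$ with the following properties.
\begin{enumerate}
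\item[A.] For the simple sequence, $\liminf_n\mathsf H(\xi_1\cdots\xi_n)/n>0$, where the product is taken in $\Gamma_0$.
\item[B.] Every $K$-regular sequence of length $n_k$ and ratio at most $\rho_*$ satisfies $\mathsf H(\xi_1\cdots\xi_{n_k})\le\eps_kn_k$.
\end{enumerate}
\end{theorem}

Our graph is amenable, so the conjecture that SAW is ballistic on non-amenable graphs is not affected. Part B of Theorem \ref{group} also applies to independent letters with other weights. It therefore shows in passing that zero speed of a symmetric finitely supported random walk can depend on the step distribution. This is the stability problem for the Liouville property; see \cite{FF}, and \cite{Ly,Be91} for examples among general graphs.

The approach is as follows. In $G$, the generators that move the coordinate $x$ lie in triangles. This makes the SAW a regular sequence with ratio below $1/6$. The group $\Gamma_0$ stores the letters $u^{\pm1}$ as vectors in a linear space. At each of infinitely many scales it measures the ratio, and applies involutions that shift a grading of that space. If the ratio is small, the involutions commute, the grading spreads diffusively, and the stored vectors span few dimensions. If the ratio is $1/6$, they anticommute, the top degree grows linearly, and most stored vectors are independent.

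Several tools come from earlier work. Placing generators far apart on a line goes back to Neumann and Neumann \cite{NN}, and Brieussel and Zheng \cite{BZ} use this to prescribe the speed of random walks. Bounding entropy below by the rank of an orbit is in the spirit of Erschler and Frisch \cite{EF}. The passage from small entropy to small speed adapts Karlsson and Ledrappier \cite{KL}. Our treatment of self-avoidance as a small perturbation is an elementary relative of the lace expansion \cite{BS}.

In Section \ref{saw} we show that the SAW is a regular sequence. In Section \ref{test} we explain how the ratio is measured. Theorem \ref{group} is proved in Section \ref{pg}, and Theorem \ref{main} in Section \ref{pm}. The letter $C$ denotes constants that may change from line to line.

\section{Self-avoiding walks as regular sequences}\label{saw}

Let $\Pi'$ be the free group on $a,b,f,u,\alpha_1,\dots,\alpha_{44},\alpha'_1,\dots,\alpha'_{44}$, and let $\Pi=\langle\iota\mid\iota^2\rangle*\Pi'$. Let $S$ consist of $\iota$, the free generators, $ab$, and their inverses. Then $|S|=187$. The Cayley graph of $\Pi$ is a tree of cliques: an edge labelled $a$, $b$ or $ab$ lies in exactly one triangle, and all other edges are bridges.

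We turn elements of $S$ into letters by $a,b\mapsto t$, $ab\mapsto t^2$, $f\mapsto f$, $u\mapsto u$, sending the remaining generators to $1$. The flips lift to automorphisms of $\Pi$ that preserve $S$; for the $t$-flip take $a\mapsto b^{-1}$, $b\mapsto a^{-1}$.

Let $\Gamma=\langle t,f,u\rangle$ be any group on which both flips define automorphisms. Since $\Pi$ is residually finite, it has a characteristic subgroup of finite index with no nontrivial element of length at most $R$. Let $\Pi_R$ be the quotient. Let $G=G(\Gamma,R)$ be the Cayley graph, with respect to $S$, of the image of $\Pi$ in
\[\Pi_R\times\ZZ^{44}\times\ZZ^{44}\times\Gamma,\]
where the middle factors record the exponents of the $\alpha_i$ and of the $\alpha_i'$. The two flips, the inversion of any $\alpha_i$ or $\alpha'_i$, and the exchange $\alpha\leftrightarrow\alpha'$ are automorphisms of $G$. \emph{No constant in this section depends on $\Gamma$.}

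A \textbf{block} is a word consisting of $\iota$ followed by a nonempty SAW of $\Pi'$. Any concatenation of blocks is self-avoiding in $\Pi$. Give a word of length $l$ the weight $z^l$, and let $\zeta(z)$ be the total weight of blocks. Define $z_1$ by $\zeta(z_1)=2$. This point lies strictly inside the disc of convergence, since $\zeta$ diverges at its radius of convergence. Also $1/187<z_1<1/50$. We take $z\in[1/187,z_1]$. The normalized law $m_z$ of a block then has uniformly exponential tails. Let $Z_n$ be the total weight of the concatenations of $n$ blocks that are self-avoiding in $G$, and let $\BB_n$ be the corresponding probability measure.

The \textbf{shape} of a word is obtained by replacing every generator other than $\iota$ and the $\alpha_i^{\pm1}$ by a star. A \textbf{link} is a pair of times $s<s'$, with $s'-s>R$, at which the $\alpha$-coordinates agree. Every self-intersection of a concatenation of blocks is a link. A boundary between blocks is a \textbf{cut} if it is not strictly between the two times of any link. The cuts, including the two ends, divide the word into \textbf{segments}. A block is \textbf{free} if it is a segment and has shape $\iota*$.

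All of these notions depend only on the shape, and the word is self-avoiding if and only if each segment is. Hence:
\begin{equation}\label{cond}
\parbox{0.85\textwidth}{Given the shape, the segments are independent under $\BB_n$. Each has a law invariant under the flips and under inversion of any $\alpha'_i$. The star in a free block is uniform on $S\setminus\{\iota,\alpha_i^{\pm1}\}$.}
\end{equation}
Let $D_i$ be the length of the maximal stretch without free blocks around the $i$th boundary.

\begin{lemma}\label{boot}
Let $c=1/(8\cdot187^2)$ and $\eps=c/200$. For all large $R$,
\begin{equation}\label{mult}
Z_1\ge(1-\eps)\zeta(z),\qquad (1-\eps)Z_mZ_n\le Z_{m+n}\le Z_mZ_n .
\end{equation}
Moreover, under $\BB_n$ every block is free with probability at least $c$, and $\EE D_i^6\le C$ with $C$ independent of $n$ and $R$.
\end{lemma}

We shall often use the following consequence of \eqref{mult}, which we call \textbf{domination}:
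\[\BB_{n_1+\dots+n_r}\le(1-\eps)^{-(r-1)}\,\BB_{n_1}\otimes\dots\otimes\BB_{n_r},\qquad \BB_1\le(1-\eps)^{-1}m_z .\]

\begin{proof}
Blocks of length at most $R$ are self-avoiding in $G$, which gives the bound on $Z_1$. The upper bound on $Z_{m+n}$ is clear. Let $p_m$ be the largest atom of the $\alpha$-displacement under $\BB_m$. By symmetry it is also the largest atom of the $\alpha'$-displacement. We prove by induction on $n$ that \eqref{mult} holds for total length at most $n$, and that $p_m\le C_1m^{-20}$ for $m\le n$. Here $C_1\ge1$ is an absolute constant, and the case $n=1$ is trivial.

Assume both statements for $n$, and concatenate independent samples of $\BB_m$ and $\BB_{n+1-m}$. Consider two blocks whose indices differ by $r\ge1$. The junction divides the blocks between them into at most two pieces. Apply domination, and condition on everything except the longer piece. A link between two given vertices of our blocks prescribes the displacement of that piece. It also requires these $r+1$ blocks to have total length above $R$. Therefore
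\begin{equation}\label{link}
\PP(\text{a link joins the two blocks})\le C\min\{C_1r^{-20},\ r/R\}.
\end{equation}
At most $r$ such pairs straddle a given boundary. So, for $R$ large, a given boundary is a cut with probability at least $1-\eps$. Applied to the junction, this proves \eqref{mult} for total length $n+1$. The same argument now gives \eqref{link} and the bound on cuts under every $\BB_m$ with $m\le n+1$.

Since $m_z(\iota*)\ge4c$, domination shows that a given block has shape $\iota*$ with probability at least $3c$. Hence it is free with probability at least $c$. Consequently a sample of $\BB_l$, $l\le n+1$, has at least $cl/2$ free blocks with probability at least $c/2$. Given such a shape, \eqref{cond} shows that the $\alpha'$-displacement has atoms at most $Cl^{-22}$, because it contains $cl/2$ independent steps of a lazy walk on $\ZZ^{44}$.

Divide $m=n+1$ blocks into $k=\lceil(60/c)\log m\rceil$ nearly equal pieces; we may assume $m$ exceeds an absolute constant. Domination gives
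\[p_m\le(1-\eps)^{-k}\big[(1-c/2)^k+C(m/k)^{-22}\big]\le C_1m^{-20},\]
with $C_1$ independent of $R$. This completes the induction.

Finally, divide any window of $m$ blocks into $k$ pieces in the same way. Except with probability $(1-\eps)^{-k-1}(1-c)^k\le Cm^{-20}$, the middle block of some piece is free within that piece. It is then free in the whole walk, unless a link spanning at least $m/(3k)$ blocks straddles one of its ends. By \eqref{link}, the window therefore has no free block with probability at most $Cm^{-17}$. Block lengths have exponential tails, so $\PP(D_i>l)\le Cl^{-8}$.
\end{proof}

\begin{lemma}\label{crit}
For large $R$, the value $z=1/\mu$ lies in $(1/187,z_1]$, and $Z_n\le2$ for all $n$ at this value.
\end{lemma}

\begin{proof}
Clearly $\mu\le186$, and $\sum_nZ_n\le\sum_nc_nz^n<\infty$ when $z<1/\mu$. By \eqref{mult}, $Z_n\to\infty$ at $z_1$, so $1/\mu\le z_1$. For $z<1/\mu$, summability and $Z_{jn}\ge((1-\eps)Z_n)^j$ force $(1-\eps)Z_n<1$. Now let $z\uparrow1/\mu$.
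\end{proof}

From now on $z=1/\mu$. Under $\BB_n$, let $\xi_i$ be the segment ending with the $i$th block, written in letters. If the $i$th boundary is not a cut, let $\xi_i$ be empty.

\begin{lemma}\label{sawreg}
There are $R$, $K$ and $\rho_*<1/6$ such that, for every $\Gamma$ and $n$, the sequence $\xi_1,\dots,\xi_n$ is $K$-regular with ratio at most $\rho_*$.
\end{lemma}

\begin{proof}
Parts (1) and (2) of Assumption \ref{reg} follow from \eqref{cond} and $|\xi_i|\le D_i+2$.

Fix $\varphi$, and let $M_r$ and $\sigma_r$ be the mean and standard deviation of $\sum_i\varphi(\xi_i)$ under $\BB_r$. Under $\BB_{2r}$, compute this sum separately in the two halves, each with its own cuts. Only the segment containing the midpoint is affected, so the error is at most $CD_r^2$, which is bounded in $L^2$. By domination,
\[\sigma_{2r}+0\le\Big(\frac2{1-\eps}\Big)^{1/2}\sigma_r+C,\qquad |M_{2r}-2M_r|\le2\sigma_r+C.\]
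Hence, along powers of two, $\sigma_r\le Cr^{0.6}$, the limit $\overline\varphi=\lim M_r/r$ exists, and $|M_r-r\overline\varphi|\le Cr^{0.6}$. The same comparison gives the bound in (3) for any interval of dyadic length in $\BB_n$. Binary expansion gives it for all intervals.

For fixed $r$ and $R\to\infty$, the law $\BB_r$ approaches that of $r$ independent $m_z$-blocks, each a segment by itself. The constants above do not depend on $R$. Thus $\overline\varphi-m_z(\varphi)\to0$, uniformly in $\Gamma$. In particular $\overline\varphi$ is bounded away from $0$ and $\infty$. It remains to compute $m_z(y^2)/m_z(x^2)$.

Let $W(g)$ be the weight of the SAWs from $1$ to $g$ in $\Pi'$. It is a product over the cliques crossed by the geodesic, with a factor $z$ for a bridge and $\gamma=z+z^2$ for a triangle. The inverse of such a kernel on a tree of cliques is the sum of the inverses of its restrictions to the cliques, minus a diagonal term. So the convolution inverse of $W$ is supported on the identity and the generators. Its value at a generator $s$ is $-\beta_s$, where $\beta_s$ equals
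\[\beta=\frac z{1-z^2}\quad\text{for a bridge},\qquad\beta'=\frac{\gamma}{(1-\gamma)(1+2\gamma)}\quad\text{for a triangle edge}.\]
Take Fourier transforms along the homomorphism $x$ and differentiate twice at $0$. This gives
\[\sum_gW(g)x(g)^2=\Big(\sum_gW(g)\Big)^2\sum_s\beta_sx(s)^2,\]
and likewise for $y$. Therefore $m_z(y^2)/m_z(x^2)=2\beta/(12\beta')$. The inequality $\beta<\beta'$ simplifies to $3z^3+2z^4>0$. So this ratio is bounded away from $1/6$ on $[1/187,z_1]$, and the lemma follows on taking $R$ large.
\end{proof}

\section{Measuring the ratio}\label{test}

Fix $K$ and $\rho_*<1/6$, enlarging $K$ so that the simple sequence is $K$-regular. Choose $\theta$ and an odd integer $Q>4$ with
\begin{equation}\label{theta}
\frac{\rho_*}{2(1-4/Q)}<\theta<\frac{1-4/Q}{12}.
\end{equation}

Let $N\ge4$, $\ell$ and $w$ be integers, and put $m=\lceil\sqrt{w\ell}\rceil$. A \textbf{strip} is an interval of $w$ integers. We use five disjoint strips
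\[W_Y,\ W_B,\ W_0\subset[0,\lambda\ell],\qquad W_1=[\ell,\ell+w),\qquad W_G=[N\ell,N\ell+w),\]
where $\lambda$ is small and $w\ge1/\lambda$.

A \textbf{particle} starts at $p\in\ZZ$ and reads a word, moving by $j$ when it reads $t^j$. It carries a \textbf{counter} $Y\in\ZZ/4m\ZZ$ and a \textbf{record}
\[\omega=(\omega_1,\omega_2)\in\big(\langle\beta_0\rangle*\langle\beta_1\rangle\big)\times\big(\langle\gamma_0\rangle*\langle\gamma_1\rangle\big),\]
where the four generators have order $Q$. When the particle reads $f^{\pm1}$, the following happens.
\begin{itemize}
\item In $W_Y$, the counter changes by $\pm1$.
\item In $W_B$, the record is multiplied on the right by $\beta_0^{\pm1}$ if $Y\in[0,m]$, and by $\beta_1^{\pm1}$ if $Y\in[2m,3m]$.
\item In $W_i$, $i=0,1$, the record is multiplied on the right by $\gamma_i^{\pm1}$.
\end{itemize}
A \textbf{gate visit} begins when the particle is in $W_G$, unless one is already in progress, and ends when it next reaches $W_1$. The record is constant during a gate visit. Write $|\omega_i|$ for the number of syllables of $\omega_i$. A pair with $|\omega_1|\le N^2$ and $0<|\omega_2|\le N^2$ is \textbf{fast} if $|\omega_1|\ge\theta|\omega_2|$, and \textbf{slow} otherwise.

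Put $S_i=p+x(\xi_1)+\dots+x(\xi_i)$. For a strip $W$, put
\[O^\varphi_i=\frac1{w\ell}\sum_{j\le i}\mathbf 1\{S_{j-1}\in W\}\,\varphi(\xi_j).\]

\begin{lemma}\label{scale}
Consider $K$-regular sequences of length $\lfloor\tau\ell^2\rfloor$, with $\tau$ and $N$ fixed and $\lambda\to0$. Suppose that $p/\ell$ and the numbers $\overline\varphi$ converge. With time scaled by $\ell^2$, the following limits hold jointly in law.
\begin{enumerate}
\item $S/\ell$ converges to a Brownian motion $B$ of variance $\overline{x^2}$.
\item If $W/\ell$ shrinks to $q$, then $O^\varphi$ converges to $(\overline\varphi/\overline{x^2})L^q$, where $L^q$ is the semimartingale local time of $B$.
\item The change in the counter, lifted to $\ZZ$ and divided by $m$, converges to $B'(\rho L^0)$, where $B'$ is an independent standard Brownian motion.
\end{enumerate}
Part (2) remains true if we count only the words read entirely inside $W$.
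\end{lemma}

\begin{proof}
Condition on the words up to flips. The flips are then independent and uniform. By the fourth moment bound, $\max_i|\xi_i|=O(\sqrt\ell)=o(m)$ in probability. Part (1) follows from the invariance principle for sums with independent signs.

By Chebyshev's inequality at dyadic times, with probability tending to one there are, for every $j\ge\ell$, at least $j/(4K)$ indices $i\le j$ with $x(\xi_i)\ne0$. We work on this event. The Littlewood--Offord inequality \cite{Er} bounds the conditional probabilities:
\begin{equation}\label{LO}
\PP(S_j=s)\le C/\sqrt j\qquad(s\in\ZZ,\ j\ge\ell).
\end{equation}
Times before $\ell$ contribute $O(1/w)$ to $O^\varphi$. By \eqref{LO}, the words $\xi_j$ that start within $2|\xi_j|$ of an end of $W$ have expected total $\sum|\xi_j|^2$ at most $C\ell=o(w\ell)$. So these words may be ignored.

Divide time into windows of length $w$, and put $\psi=\varphi-(\overline\varphi/\overline{x^2})x^2$. In the window starting at $j$, replace $\mathbf 1\{S_i\in W\}$ by $\mathbf 1\{S_j\in W\}$. The oscillation of $S$ in the window is $O(\sqrt w)$ in $L^2$, so the expected error is at most $Cw^{3/2}/\sqrt j$. After the replacement, the window contributes at most $Cw\cdot w^{2/3}/\sqrt j$ in mean, by Assumption \ref{reg}(3). Summing over windows and dividing by $w\ell$ gives $O(w^{-1/3})$. Incomplete windows contribute $O(w^{-1/2})$, uniformly in time, by the second moment bound on window sums. Thus $O^\psi\to0$ uniformly in probability, and it suffices to treat $\varphi=x^2$.

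Let $F(s)=w^{-1}\sum_{k\in W}|s-k|$. For an integer $h\ge0$,
\[\tfrac12\big[F(s+h)+F(s-h)\big]-F(s)=w^{-1}\sum_{k\in W}(h-|s-k|)^+.\]
This equals $\mathbf 1\{s\in W\}h^2/w$ unless $s$ is within $h$ of an end of $W$. Hence $(F(S_i)-F(S_0))/\ell$ is the sum of $O_i^{x^2}$, a negligible error and a martingale. The martingale increments are those of $S/\ell$ times a factor in $[-1,1]$. Away from $W$ this factor is the sign of $S/\ell-q$. By \eqref{LO}, an $\eta$-neighbourhood of $q$ contributes $O(\eta)+o(1)$ to the expected quadratic variation. So the martingale converges jointly to $\int\operatorname{sgn}(B-q)\,dB$, and Tanaka's formula gives (2).

Given also the $t$-flips, the counter is a sum of terms of size $o(m)$ with independent signs. Its quadratic variation is $w\ell(O^{y^2}+o(1))$, with $W=W_Y$. This gives (3).
\end{proof}

\begin{lemma}\label{tst}
Given $T,J\ge1$ and $\eta>0$, the following hold if $N$ is large and $\lambda$ is then small enough, for any initial counter.
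\begin{enumerate}
\item Let a particle starting anywhere read a $K$-regular sequence of length $T(N\ell)^2$ and ratio at most $\rho_*$. With probability at least $1-\eta$, the increment of the record between any two of its first $J$ gate visits is slow. The number $j$ of its gate visits satisfies $\EE\sqrt{1+\min(j,J)}\le CT^{1/4}$, where $C$ depends only on $K$.
\item Let a particle starting at $0$ read the infinite simple sequence. With probability at least $1-\eta$, the increment of the record between any two of its first $J$ gate visits is fast.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $N$, let $\lambda\to0$, and apply Lemma \ref{scale} along subsequences. Starting points with $|p|/\ell\to\infty$ are trivial. In (2), take $\tau$ so large that $J$ gate visits are completed with probability close to one.

Gate visits become visits of $B$ to $N$ separated by visits to $1$. By Doob's upcrossing inequality, their mean number up to time $TN^2$ is at most $C\sqrt T$. This proves the bound on $j$.

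Between two gate visits, $\omega_2$ receives one unreduced syllable for each passage between $W_0$ and $W_1$. In the limit, each syllable carries positive local time. So it contains a diverging number of words with $|y|=1$ read inside the strip. Given the $t$-flips, different syllables use different $f$-flips. Their exponents are therefore asymptotically independent and uniform modulo $Q$. Similarly, $\omega_1$ receives at most one syllable for each passage of the counter between $[0,m]$ and $[2m,3m]$, plus one. For the simple sequence every passage gives a syllable in the limit, and these exponents too are independent and uniform. Indeed, $W_B$ and $W_Y$ have the same limiting local time and use different letters.

Now let $N\to\infty$ in the limiting model. Let $L$ be the local time at $0$ between two specified gate visits among the first $J$. Then $L/N$ and $N/L$ are tight. Each passage from $0$ to $1$ adds local time of mean $2$, so there are $(1+o(1))L$ passages in the two directions together. The mean time for $B'$ to leave $(-1,2)$ from $1$ is $2$, so the counter makes $(1+o(1))\rho L/2$ passages.

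Call a syllable exceptional if it is trivial and of a different type from the last syllable of the current reduced word, or if it cancels that last syllable. This has conditional probability $1/Q$. Of $n$ alternating syllables, the reduced word retains at least $n-1$ minus three times the number of exceptional ones. Reduction thus keeps a fraction at least $1-4/Q$, with probability tending to one. Both assertions follow from \eqref{theta} and a union bound over the pairs of gate visits.
\end{proof}

\section{Proof of Theorem \ref{group}}\label{pg}

\subsection{Construction of the group}

Let $\FF=\FF_3$. All operators act on the right. For each \textbf{level} $k\ge1$ we choose a finite-dimensional $\FF$-space $V_k$, a vector $v_k\in V_k$, and finitely many disjoint intervals of positive integers, called \textbf{pieces}. Each piece carries an invertible operator on $V_k$.

Let $V=\bigotimes_kV_k$ be the direct limit of the finite tensor products along the $v_k$, and let $v=\bigotimes_kv_k$. For $p$ in a piece of level $k$, let $\mathbf f(p)$ be its operator, acting on the $k$th factor. Elsewhere let $\mathbf f(p)=1$. Define $\Gamma_0$ to be generated by the following permutations of $\ZZ\times V$:
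\[(p,h)t=(p+1,h),\qquad(p,h)f=(p,h\mathbf f(p)),\qquad(p,h)u=(p,h+\mathbf 1_{p=0}\,v).\]
An element of $\Gamma_0$ consists of a shift and, for each starting point $p$, an affine map of $V$. When a particle reads $u^{\pm1}$ at $0$, we say that it \textbf{inserts} $v$. The translation part of its affine map is a signed sum of the inserted vectors, each moved by the operators read afterwards.

The gaps between pieces will tend to infinity. So the subgroup of elements acting at only finitely many $p$ has a metabelian quotient. That subgroup is locally finite, and hence $\Gamma_0$ is amenable.

Let $\delta_k=2^{-k}\delta_0$, with $\delta_0$ small, and let $d_0=\lceil1/\delta_1\rceil$. Suppose the levels below $k$ have been built inside $[0,d]$, where $d=d_{k-1}$. Write $\delta=\delta_k$ and $\Delta=\dim(V_1\otimes\dots\otimes V_{k-1})$. The constants $C$ below do not depend on $k$. We make the following choices, in order.

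\emph{Step 1.} Choose an integer $T$ with $\Delta\delta^{-3}T^{-1/4}\le\delta^2$. Choose $J\ge\sqrt T/(\delta^2\delta_{k+1})$ so large that a Brownian motion of variance $K$ makes fewer than $J-1$ successive displacements of size $1/3$ before time $T$, with probability at least $1-\delta$. Choose $N$ and $\lambda$ by Lemma \ref{tst}, with $\eta=1/J\le\delta$.

\emph{Step 2.} The group of records is residually finite. Choose a finite quotient $A$ that is injective on $\{|\omega_1|,|\omega_2|\le N^2\}$, and let $E\subset A$ be the image of the fast records. Then $E=E^{-1}$, $1\notin E$, and no slow record maps to $E\cup\{1\}$.

Let $\mathcal P$ be the group of order $2^{|A|+1}$ generated by a central involution $\kappa$ and involutions $P_\omega$, $\omega\in A$, with
\[P_\omega P_{\omega'}=\kappa P_{\omega'}P_\omega\ \text{ if }\omega^{-1}\omega'\in E,\qquad P_\omega P_{\omega'}=P_{\omega'}P_\omega\ \text{ otherwise}.\]
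Put $\Lambda=\mathcal P\rtimes A$, so that $P_\omega=\omega P_1\omega^{-1}$, and put $H=\FF[\Lambda]/(\kappa+1)$. Then $\dim H=|\Lambda|/2$. On $H\otimes\FF^{\ZZ/(2J+1)\ZZ}$ define involutions $g_\omega$, the \textbf{gates}, by
\[(h\otimes e_i)g_\omega=h\otimes e_{\sigma-i}\qquad\text{when }hP_\omega=\sigma h,\quad\sigma=\pm1.\]
Thus $g_\omega=\omega g_1\omega^{-1}$. We call $i$ the \textbf{height}.

\emph{Step 3.} Fix an integer $w\ge1/\lambda$. The pieces of level $k$ are the three sites $2d,3d,4d$, then one site for each element of $\Lambda$, and then the five strips $W_Y,W_B,W_0,W_1,W_G$. Consecutive pieces are at distance at least $d$. Only the positions of the last two depend on $\ell$.

\emph{Step 4.} Take $\ell$ very large, in terms of all the previous choices. Let $\TT=(\ZZ/q\ZZ)^3$, with $q$ such that
\begin{equation}\label{balance}
\delta^{-2}N\ell\le4m\,|\TT|\,|\Lambda|\le2\delta^{-2}N\ell.
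\end{equation}
This is possible, and $q\to\infty$ with $\ell$, since $m\sim\sqrt{w\ell}$. Put
\[V_k=\FF^{\ZZ/4m\ZZ}\otimes\FF^{\TT}\otimes H\otimes\FF^{\ZZ/(2J+1)\ZZ},\qquad v_k=e_0\otimes e_0\otimes1\otimes e_0.\]
The pieces carry the following operators.
\begin{itemize}
\item The three sites translate the three coordinates of $\TT$ by one.
\item The site of $c\in\Lambda$ multiplies $H$ on the left by $c^{-1}$.
\item $W_Y$ translates the first factor by one.
\item $W_B$ multiplies $H$ on the right by $\beta_0$ or $\beta_1$ when the index of the first factor lies in $[0,m]$ or $[2m,3m]$ respectively, and acts trivially otherwise.
\item $W_0$ and $W_1$ multiply $H$ on the right by $\gamma_0$ and $\gamma_1$.
\item $W_G$ applies $g_1$.
\end{itemize}
Finally, put $n_k=T(N\ell)^2$, $d_k=\lceil\sqrt TN\ell/\delta\rceil$ and $i_k=\lceil d_k/\delta_{k+1}\rceil$. Define $i_0$ from $d_0$ in the same way.

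\subsection{The inserted vectors}

Follow one particle from time $0$ to time $s_*$, and consider a vector it inserts at time $s$. Let $Y(s)$ and $\tau(s)\in\TT$ be the accumulated translations. Let $c(s)\in\Lambda$ be the accumulated product at the $\Lambda$-sites. Let $\omega(\cdot)$ be the record computed with initial counter $-Y(s)$.

Call a gate visit \textbf{effective} if an odd number of letters $f^{\pm1}$ is read in $W_G$ during it. Let $\omega^1,\dots,\omega^j$ be the records at the effective visits, and suppose $r$ of them precede $s$. At time $s_*$ the level $k$ factor of the vector is
\begin{equation}\label{vec}
e_{Y(s_*)-Y(s)}\otimes e_{\tau(s_*)-\tau(s)}\otimes\Big[\big(c(s_*)^{-1}c(s)\,\omega(s)^{-1}\otimes e_0\big)\,g_{\omega^{r+1}}\cdots g_{\omega^j}\,\omega(s_*)\Big].
\end{equation}

\begin{lemma}\label{lin}
Let $\omega^1,\dots,\omega^j\in A$ with $j\le J$. Put $U_r=(H\otimes e_0)g_{\omega^{r+1}}\cdots g_{\omega^j}$ and $U=U_0+\dots+U_j$.
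\begin{enumerate}
\item Always $\dim U\le(2j+1)\dim H$. If the $P_{\omega^i}$ are distinct and commute, then $\dim U\le C\sqrt{j+1}\,\dim H$.
\item Suppose $j\ge1$ and consecutive $P_{\omega^i}$ anticommute on $H$. Then $(1\otimes e_0)g_{\omega^1}\cdots g_{\omega^j}$ is not in the span of $U_1,\dots,U_j$ and the vectors $(c\otimes e_0)g_{\omega^1}\cdots g_{\omega^j}$ with $c\in\Lambda\setminus\langle\kappa,P_{\omega^1}\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
All heights in $U_r$ lie in $[-(j-r),j-r]$, which gives the first bound. In the commuting case, the $P_{\omega^i}$ and $\kappa$ generate an elementary abelian group of order $2^{j+1}$. So the $2^j$ joint eigenspaces in $H$ have equal dimension. On the eigenspace with signs $\sigma_i$, the space $U_r$ has the single height $\sigma_j-\sigma_{j-1}+\dots\pm\sigma_{r+1}$. Averaged over the signs, the number of heights that occur is the mean size of the range of a $j$-step simple random walk. This proves (1).

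For (2), put $\Theta_i=(1+(-1)^{j-i}P_{\omega^i})/2$. The component of $(h\otimes e_0)g_{\omega^1}\cdots g_{\omega^j}$ at height $j$ is $h\Theta_1\cdots\Theta_j$. The spaces $U_r$ with $r\ge1$ vanish at this height. Anticommutation gives $\Theta_i\Theta_{i+1}\Theta_i=\Theta_i/2$, so $\Theta_2\cdots\Theta_j$ is injective on $H\Theta_1$. Finally, $c\Theta_1$ is nonzero and supported on the coset $c\langle\kappa,P_{\omega^1}\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{group} A}

Let a particle insert a vector at time $s_0=0$ and then read the simple sequence. Let $s_1<s_2<\cdots$ be its later insertion times. The \textbf{cycles} between insertions are independent and identically distributed.

\begin{lemma}\label{indep}
With probability at least $1-C\delta_k$, the level $k$ factor of the vector inserted at time $0$ is not in the span of the level $k$ factors of those inserted at times $s_i$, $i_{k-1}<i\le i_k$.
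\end{lemma}

The vectors are compared at any common later time. The choice of time is immaterial, since the operators are invertible.

\begin{proof}
Use \eqref{vec} with $s_*=s_{i_k}$. By gambler's ruin, a cycle contains at most $C/(N\ell)$ gate visits on average, and contains an effective one with probability at least $1/(CN\ell)$. Put $i_*=N\ell/\delta\le i_k$. By the choice of $J$ and Lemma \ref{tst}(2), the following hold with probability at least $1-C\delta$.
\begin{itemize}
\item There are at most $J$ gate visits before $s_*$.
\item With initial counter $0$, all record increments between them are fast.
\item An effective visit occurs within the first $i_*$ cycles.
\end{itemize}
On this event Lemma \ref{lin}(2) applies. Left multiplication by $c(s_*)^{-1}$ commutes with the gates. So the conclusion can fail only if some $i\in(i_{k-1},i_*]$ satisfies
\begin{equation}\label{coin}
Y(s_i)=0,\qquad\tau(s_i)=0,\qquad c(s_i)\in\langle\kappa,P_{\omega^1}\rangle\,\omega(s_i),
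\end{equation}
where $\omega$ is computed with initial counter $0$.

Hide each letter $f^{\pm1},u^{\pm1}$ read away from $0$, and condition on everything else. The hidden letters are independent and uniform on these four values. The number of hidden letters at a site $p\ne0$ in one cycle has mean $2$, because counting measure is stationary, and variance at most $C|p|$. With probability at least $1-C\delta$, the conditioning has the following three properties, where $I$ does not depend on $\ell$.

First, for all $i>i_{k-1}$, each of the sites $2d,3d,4d$ has at least $i$ hidden letters by time $s_i$. By Kolmogorov's inequality on dyadic intervals, this fails with probability at most $Cd/i_{k-1}\le C\delta$.

Second, for all $i\ge I$, the strip $W_Y$ has at least $wi$ hidden letters by time $s_i$. This follows from the law of large numbers.

Third, for all $i\ge I$, the conditional law of $c(s_i)$ has atoms at most $2/|\Lambda|$. Indeed, cycles of bounded length with a hidden letter at every $\Lambda$-site occur infinitely often. The increment of $c$ in such a cycle has conditional law bounded below on $\Lambda$, so Doeblin's argument applies.

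Different pieces use different hidden letters. In particular $\tau$ and $c$ are conditionally independent of each other and of $Y$, $\omega$, $\omega^1$. The conditional probability of \eqref{coin} is therefore at most $C(i^{-3/2}+|\TT|^{-1})$. For $i\ge I$ this bound may be multiplied by $C|\Lambda|^{-1}((wi)^{-1/2}+m^{-1})$ or by $1$, whichever is smaller. Summing over $i$ gives at most
\[C\,i_{k-1}^{-1/2}+\frac{CI}{|\TT|}+\frac{C}{|\TT||\Lambda|}\Big(\sqrt{i_*/w}+\frac{i_*}m\Big).\]
The first term is at most $C\delta$, since $i_{k-1}\ge\delta^{-2}$. The second is at most $\delta$ for large $\ell$. Since $\sqrt{i_*/w}\le Ci_*/m$, the third is at most $C\delta$ by \eqref{balance}.
\end{proof}

Choose $\delta_0$ so that $\sum_kC\delta_k\le1/2$. With probability at least $1/2$, the conclusion of Lemma \ref{indep} then holds at every level. At each level choose a linear functional equal to $1$ on the factor of the initial vector and to $0$ on the listed later factors. Only finitely many levels act in a finite time. The tensor product of sufficiently many of these functionals shows that the initial vector is not in the span of those inserted at times $s_i$, $i>i_0$. Call an insertion \textbf{good} if it has this property.

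Every letter $u^{\pm1}$ is inserted by exactly one particle. So the first $n$ letters contain at least $n/187$ good insertions on average. We can select a fraction at least $1/(i_0+1)$ of them such that those belonging to the same particle are more than $i_0$ insertions apart. The selected vectors are linearly independent in $\bigoplus_pV$.

Condition on everything except the signs of the letters $u^{\pm1}$ that are selected; the selection does not depend on these signs. Distinct choices of these signs give distinct elements of $\Gamma_0$. Hence
\[\mathsf H(\xi_1\cdots\xi_n)\ge\frac{n\log2}{187(i_0+1)}.\tag*{$\Box$}\]

\subsection{Proof of Theorem \ref{group} B}

Fix $k$, write $n=n_k$, and let all particles read the given sequence. By Markov's inequality, Lemma \ref{scale}(1) and the choice of $J$, the following event $\Omega$ has probability at least $1-C\delta$ when $\ell$ is large:
\begin{itemize}
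\item there are at most $n/\delta$ letters;
\item the displacement stays below $d_k/3$ in absolute value;
\item no particle makes more than $J$ gate visits at level $k$.
\end{itemize}
We count the group elements that can arise on $\Omega$.

Let $\Phi(r)$ be the total exponent of the letters $f^{\pm1}$ read when the displacement is $r$. The final shift and $\Phi$ have $\exp(O(\ell\log\ell))$ possible values. Here and below, $O(\cdot)$ refers to $\ell\to\infty$ with the earlier choices fixed. A particle that visits a piece of level above $k$ visits no other piece and does not visit $0$. Its affine map is determined by $\Phi$.

Apart from these, at most $3d_k+1$ particles have a nontrivial affine map. Their linear parts lie in the group generated by the operators of levels at most $k$. This group has order $\exp(O(m))$, since the right multiplications and the gates generate a finite group independent of $\ell$.

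For such a particle $p$ and an initial counter $Y$, let $U(p,Y)$ be the space $U$ of Lemma \ref{lin} formed from its effective visits, multiplied on the right by its final record. By \eqref{vec}, the translation part of $p$ lies in a space of dimension $\Delta|\TT|\sum_Y\dim U(p,Y)$. This space is determined by the final counter and, for each $Y$, by at most $J+1$ elements of $A$. All these data, for all particles, have $\exp(O(\ell m))=\exp(o(n))$ possible values.

If all record increments between gate visits are slow, then the $P_{\omega^i}$ are distinct and commute. By Lemmas \ref{tst}(1) and \ref{lin}(1),
\[\EE\big[\mathbf 1_\Omega\dim U(p,Y)\big]\le\big(CT^{1/4}+(2J+1)\eta\big)\dim H\le CT^{1/4}\dim H.\]
By \eqref{balance} and Step 1, the total dimension available to the translation parts has expectation on $\Omega$ at most
\[Cd_k\cdot\Delta\cdot\delta^{-2}N\ell\cdot T^{1/4}\le C\Delta\delta^{-3}T^{-1/4}\,n\le C\delta^2n.\]
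So the total dimension is at most $\delta n$, except with probability $C\delta$.

Thus $\xi_1\cdots\xi_n$ lies in a fixed set of size $e^{C\delta n}$ with probability at least $1-C\delta$. On the complementary event we describe the word itself. By Cauchy--Schwarz, this adds at most $C\sqrt\delta\,n$ to the entropy. Part B follows with $\eps_k=C\sqrt{\delta_k}$. \hfill$\Box$

\section{Proof of Theorem \ref{main}}\label{pm}

Take $R$, $K$ and $\rho_*$ from Lemma \ref{sawreg}, and then $\Gamma_0$ from Theorem \ref{group}. There is no circularity, since these constants do not depend on $\Gamma$. Let $\Gamma\le\Gamma_0^4$ be generated by
\[(t,t^{-1},t,t^{-1}),\qquad(f,f,f^{-1},f^{-1}),\qquad(u,u,u,u),\]
which we again call $t,f,u$. Both flips are automorphisms of $\Gamma$. Let $G=G(\Gamma,R)$. Its group is amenable and maps onto $\ZZ^{88}$, so it has one end.

\medskip\noindent\textbf{Proof of Theorem \ref{main} A.}
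The steps of simple random walk $X_n$ on $G$ project to the simple sequence in $\Gamma_0$. Hence $\mathsf H(X_n)$ grows linearly. Since $\mathsf H(X_n)\le C(\EE|X_n|+1)$, the speed $\lim\EE|X_n|/n$ is positive. \hfill$\Box$

\begin{lemma}\label{speed}
Under $\BB_n$, the endpoint has expected distance $o(n)$ from the identity.
\end{lemma}

\begin{proof}
The map to $\ZZ^{88}\times\Gamma$ is onto with finite kernel, and each generator moves at most one of the two factors. So distance in $G$ is at most a constant plus the sum of the distances in the factors. By \eqref{cond} and symmetry, the $\ZZ^{88}$-displacement has mean $O(\sqrt n)$. Let $X$ be the endpoint in $\Gamma$; until the last paragraph, $|\cdot|$ is word length in $\Gamma$.

First let $n=n_k$. Each of the four coordinates of $X$ is the product of a regular sequence, so $\mathsf H(X)\le4\eps_kn$. Condition on the shape, and write
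\[X=g_0s_1g_1\cdots s_rg_r,\]
where the $s_j$ come from the free blocks. By \eqref{cond} these factors are independent. Let $X_j=g_js_{j+1}\cdots g_r$, let $\nu_j$ be its conditional law, and put $I_j=\mathsf H(s_jX_j)-\mathsf H(X_j)$, with entropies conditional on the given shape. Since $\mathsf H(X_{j-1})\ge\mathsf H(s_jX_j)$, we have $\EE\sum_jI_j\le4\eps_kn$.

The quantity $I_j$ is the mutual information between $s_j$ and $s_jX_j$. Every letter, including $1$, has probability at least $1/187$ under the law of $s_j$. By Pinsker's inequality and the triangle inequality,
\[\|g\nu_j-\nu_j\|_1\le C|g|\sqrt{I_j}\qquad(g\in\Gamma).\]
Put $\psi_j(g)=\int(|gh|-|h|)\,d\nu_j(h)$. The integrand is bounded by $|g|$, so
\[|\psi_j(gg')-\psi_j(g)-\psi_j(g')|\le C|g||g'|\sqrt{I_j}.\]
As $u^3=1$, it follows that every word $\xi$ satisfies
\[\psi_j(\xi)=x(\xi)\psi_j(t)+y(\xi)\psi_j(f)+O\big(|\xi|^2\sqrt{I_j}\big).\]
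Apply this to the word $g_{j-1}s_j$. Its length $l_j$ is determined by the shape, and by the flips its exponents $x$ and $y$ have conditional mean zero. Hence the conditional mean of $|X_{j-1}|-|X_j|$ is at most $Cl_j^2\sqrt{I_j}$. Lemma \ref{boot} gives $\EE\sum_jl_j^4\le Cn$ and $\EE|g_r|\le C$. By Cauchy--Schwarz,
\[\EE|X|\le C\sqrt{\eps_k}\,n+C.\]

This proves the lemma along the sequence $n_k$. For general $n$, divide the walk into pieces of $n_k$ blocks and a remainder. By domination, each full piece has law at most $2\,\BB_{n_k}$. Let $n\to\infty$ and then $k\to\infty$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main} B.}
Put $a_n=c_n\mu^{-n}\ge1$. Every SAW in $G$ lifts to a SAW in $\Pi$. It therefore consists of a possibly empty SAW of $\Pi'$, then some blocks, and then possibly the generator $\iota$. At $z=1/\mu\le z_1$, the initial part has finite total weight and finite mean length. Lemmas \ref{crit} and \ref{speed} give
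\begin{equation}\label{sums}
\sum_{n\le M}a_n\le C(M+1),\qquad\sum_{n\le M}a_n\,\EE_n|\pi(n)|=o(M^2).
\end{equation}
By the first bound, more than half of the $j\in[0,n]$ satisfy $a_j\le3C$. For some $j$ this holds for both $j$ and $n-j$. Thus $a_n\le a_ja_{n-j}\le C_0$, for a constant $C_0$.

Fix $0<v<1$ and a small $\delta<v/4$. By the second bound in \eqref{sums}, there is $l$ with $\EE_l|\pi(l)|\le\delta^2l$. Hence $\PP_l(|\pi(l)|>\delta l)\le\delta$.

Divide an $n$-step SAW into $r=\lfloor n/l\rfloor$ pieces of length $l$ and a remainder. Since $1\le a_j\le C_0$ for all $j$, the joint law of the pieces is at most $C_0^{r+1}\PP_l^{\otimes r}$. If $n$ is large and the walk reaches distance $vn$, then at least $vr/2$ pieces have displacement above $\delta l$. The probability of this is at most
\[C_0\big(2C_0\,\delta^{v/2}\big)^{r}.\]
Choosing $\delta$ with $2C_0\delta^{v/2}<1$ proves \eqref{sub}. \hfill$\Box$

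\end{document}
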